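\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cdim}{cdim}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Wh}{Wh}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
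\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Wavefront sets of tempered representations]{The canonical dimension and the wavefront set of tempered representations of classical $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the wavefront set, and hence the canonical dimension, of every irreducible tempered representation of a $p$-adic special orthogonal, symplectic or unitary group. The answer is given in terms of local root numbers, with no condition on $p$ or on the depth, and it confirms a prediction of Jiang, Liu and Zhang. The leading coefficients of the local character expansion turn out to count chains of Gelfand-Tsetlin type. The proof rests on properties of generalized Whittaker quotients which we establish for all reductive $p$-adic groups. We also show that the nilpotent orbits with nonzero Whittaker quotient always form a closed set. As an application we find supercuspidal representations whose geometric wavefront sets consist of two orbits with dimensions arbitrarily far apart.
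\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $\pi$ be an irreducible smooth complex representation of a reductive $p$-adic group. The dimension of the space of vectors fixed by the $n$-th congruence subgroup grows like $q^{nd}$ for some integer $d$, called the canonical dimension (or Gelfand-Kirillov dimension) of $\pi$. It is half the largest dimension of a nilpotent orbit in the wavefront set $\WF(\pi)$. Gielen \cite{gielen} bounded it from below for compactly induced representations by counting vertices in the Bruhat-Tits building, and raised the problem of computing it exactly. In this paper we solve that problem for the tempered representations of special orthogonal, symplectic and unitary groups, by computing the whole wavefront set.

The answer is quickest to state for a unitary group. Let $(\phi,\chi)$ be the enhanced Langlands parameter of $\pi$. Consider sequences $\phi=\phi_0,\phi_1,\dots,\phi_r=0$ of tempered conjugate-self-dual parameters of alternating signs, such that the numbers $\lambda_i=\dim\phi_{i-1}-\dim\phi_i$ form a partition $\lambda$. We call such a sequence a \emph{ladder of shape $\lambda$} if there are signs $\zeta_i$ with
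\[
\chi(a)\,\eps(\tfrac12,a\otimes\phi_1^\vee)=\zeta_0^{\dim a},\qquad
\eps\bigl(\tfrac12,a\otimes(\phi_{i-1}\oplus\phi_{i+1})^\vee\bigr)=\zeta_i^{\dim a}\quad(0<i<r).
\]
Here $a$ runs over the irreducible summands of $\phi_0$, respectively $\phi_i$, which have the same sign as that parameter. Our main result (see Theorem \ref{thm:main}) says that the geometric wavefront set of $\pi$ consists of the maximal shapes of ladders. Consequently
\[
\cdim(\pi)=|\Phi^+|-\min_{\text{ladders}}\ \sum_{i\geq1}\dim\phi_i,
\]
where $\Phi^+$ is the set of positive roots. The orthogonal and symplectic cases have the same form. We also determine the rational orbits in $\WF(\pi)$ and their coefficients in the local character expansion. Each coefficient is the number of chains of tempered representations of smaller and smaller groups in which neighbours have a nonzero Bessel or Fourier-Jacobi model (see Corollary \ref{cor:rational}).

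The idea that repeated Gan-Gross-Prasad descents should compute the wavefront set is due to Jiang, Liu and Zhang \cite{jlz}, following \cite{jz}; see also \cite{jllmz}. They call the resulting set of orbits the \emph{arithmetic wavefront set}, and conjecture that its maximal elements form $\WF(\pi)$ whenever $\pi$ has a generic parameter. Corollaries \ref{cor:rational} and \ref{cor:generic} prove this over $p$-adic fields, with the descents expressed through representations. As far as we know, this case was open. Wavefront sets have been computed for depth-zero and unipotent representations of various kinds (\cite{barbaschmoy}, \cite{cmbo}, \cite{waldWF}), and for large $p$ there is an algorithm for regular supercuspidal representations \cite{tsai2}. For classical groups there are also general constraints \cite{moeglin} and bounds attached to a whole packet \cite{ac}. Our formula distinguishes the members of a packet and applies to wildly ramified parameters.

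Two of our results hold for every reductive $p$-adic group. They concern the generalized Whittaker quotient $\Wh_O(\pi)$ attached to a nilpotent orbit $O$. The first says that for any smooth $\pi$ the set of $O$ with $\Wh_O(\pi)\neq0$ is closed (see Theorem \ref{thm:closed}). Over $p$-adic fields this answers a question of Gomez, Gourevitch and Sahi \cite[\S1.3]{ggs2}, who proved it for $GL_n$. The second says that $\Wh_O$ takes unitary and tempered representations to unitary and tempered representations of the reductive centralizer of $O$ (see Theorem \ref{thm:unitary}).

Tsai \cite{tsai1} discovered that a geometric wavefront set can contain two orbits. In his example they have the same dimension. Using ladders we obtain, for every odd $k\geq3$, a supercuspidal representation of a unitary group in $2k$ variables whose geometric wavefront set is $\{(2k-2,1,1),(k,k)\}$ (see Theorem \ref{thm:example}). The dimensions of these orbits differ by $2(k-3)$.

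Our starting point is the method of Rodier \cite{rodier} and M\oe glin-Waldspurger \cite{mw}, which approximates $\Wh_O(\pi)$ by eigenspaces of open compact subgroups. We choose these subgroups so that the maps between successive eigenspaces are injective for all smooth $\pi$ at once, whether or not $O$ is maximal. This uniformity is needed because removing the first row of $O$ turns $\pi$ into a representation of a smaller group which usually has infinite length. We show that this representation is tempered, and that its Whittaker quotients are detected by its irreducible tempered quotients. These quotients are known from the local Gan-Gross-Prasad conjecture.

Sections \ref{sec:prelim} to \ref{sec:classical} make no use of the local Langlands correspondence. Sections \ref{sec:main} and \ref{sec:example} use the published proofs of the Gan-Gross-Prasad conjecture, and so depend on the endoscopic classification in the same way as those proofs do. We obtain no root number formula for exceptional or quaternionic groups, or for non-generic parameters.

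\subsection{Structure}
Section \ref{sec:prelim} recalls Whittaker quotients and their relation to the wavefront set. In Section \ref{sec:compact} we approximate them using open compact subgroups, and in Section \ref{sec:unitary} we apply this to unitary representations. Section \ref{sec:classical} expresses their dimensions for classical groups as numbers of chains. Section \ref{sec:main} translates chains into root numbers and contains the main theorem. The examples are in Section \ref{sec:example}.

\subsection{Notation}
We fix a finite extension $F$ of $\Q_p$, for any prime $p$, with ring of integers $\fo$, uniformizer $\varpi$ and residue field of order $q$. We fix a character $\psi$ of $F$ which is trivial on $\fo$ but not on $\varpi^{-1}\fo$.

The letter $G$ denotes either the group of $F$-points of a connected reductive group, in which case we call $G$ \emph{linear}, or a finite central extension of such a group. Its Lie algebra is $\g$, and $B$ is a non-degenerate invariant symmetric form on $\g$. In an extension of degree $m$ we define $\exp(X)$ as the $m$-th power of any lift of $\exp(X/m)$. This commutes with conjugation and gives the canonical lifts of unipotent subgroups.

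Representations are smooth and complex. A representation is \emph{unitary} if it has an invariant positive definite hermitian form, and \emph{tempered} if moreover its completion is weakly contained in $L^2(G)$. Neither term implies admissibility.

\section{Whittaker quotients and the wavefront set}\label{sec:prelim}
In this section we collect the known facts that we need. Let $f\in\g$ and let $\fa$ be the Lie algebra of a unipotent subgroup with $B(f,[\fa,\fa])=0$. Then $\psi_f(\exp X)\coloneqq\psi(B(f,X))$ is a character of $\exp\fa$. We write $\pi_{\fa,f}$ for the largest quotient of a representation $\pi$ on which $\exp\fa$ acts by $\psi_f$.

\begin{lemma}\label{lem:svn}
Let $\fa\subseteq\fb$ be Lie algebras of unipotent subgroups. Assume that $[\fb,\fb]\subseteq\fa$ and that $\fa$ is the radical of the form $B(f,[\cdot,\cdot])$ on $\fb$. Then $\exp\fb$ has a unique irreducible representation $\omega$ on which $\exp\fa$ acts by $\psi_f$. It is admissible and unitary, and for every $\pi$ we have
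\[
\pi_{\fa,f}\cong\omega\otimes\Hom_{\exp\fb}(\omega,\pi_{\fa,f}).
\]
If $\fl/\fa$ is a Lagrangian subspace of $\fb/\fa$, then $\dim\omega_{\fl,f}=1$. In particular, $\pi_{\fl,f}$ is independent of $\fl$ up to isomorphism.
\end{lemma}
\begin{proof}
If $\fa\neq\fb$, the quotient of $\fb$ by the kernel of $B(f,\cdot)$ on $\fa$ is a Heisenberg algebra. So this is the Stone-von Neumann theorem, see \cite[Chapter 2, I]{mvw}.
\end{proof}

Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $\g$, possibly zero, and let $O$ be the $G$-orbit of $f$. We write $\g(i)$ for the $i$-eigenspace of $\ad h$ and put
\[
\fn\coloneqq\g(\geq2),\qquad N\coloneqq\exp\fn,\qquad U\coloneqq\exp\g(\geq1).
\]
Lemma \ref{lem:svn} applies to $\fn\subseteq\g(\geq1)$ and gives a representation $\omega$ of $U$.

\begin{definition}
The \emph{Whittaker quotient} of $\pi$ attached to $O$ is
\[
\Wh_O(\pi)\coloneqq\Hom_U(\omega,\pi_{\fn,f}).
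\]
\end{definition}

The functor $\Wh_O$ is exact, and $\Wh_O(\pi)\cong\pi_{\fn+\fl,f}$ for every Lagrangian $\fl\subseteq\g(1)$.

We write $O\leq O'$ if $O$ lies in the closure of $O'$ in the $p$-adic topology. Let $G$ be linear and $\pi$ irreducible. Near the identity, the character of $\pi$ is a sum $\sum_Oc_O(\pi)\widehat{\mu_O}$ of Fourier transforms of nilpotent orbital integrals, which we normalize as in \cite{mw}. The \emph{wavefront set} $\WF(\pi)$ consists of the maximal $O$ with $c_O(\pi)\neq0$. The \emph{geometric wavefront set} consists of the maximal orbits over $\overline F$ among those containing a member of $\WF(\pi)$. For the Moy-Prasad subgroups $P_{x,n}$ at any point $x$ of the building we have
\begin{equation}\label{eq:cdim}
\cdim(\pi)\coloneqq\lim_{n\to\infty}\frac{\log_q\dim\pi^{P_{x,n}}}{n}=\max_{O\in\WF(\pi)}\frac{\dim O}{2}.
\end{equation}
See \cite[\S5.1]{barbaschmoy}, or \cite[\S7]{gielen}, where the argument does not use that $G$ is split.

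\begin{theorem}\label{thm:mw}
Let $G$ be linear and let $\pi$ be irreducible. Then $\WF(\pi)$ is the set of maximal $O$ with $\Wh_O(\pi)\neq0$. For $O\in\WF(\pi)$ we have $c_O(\pi)=\dim\Wh_O(\pi)$.
\end{theorem}
\begin{proof}
See \cite[I.16 and I.17]{mw} for odd $p$ and \cite{varma} for $p=2$.
\end{proof}

\section{Whittaker quotients and open compact subgroups}\label{sec:compact}
In this section we write $\pi_{\fn,f}$ as an increasing union of eigenspaces of open compact subgroups. The representation $\pi$ is arbitrary, and no constant depends on it.

\subsection{The subgroups and their characters}
Choose any lattices $L(i)\subseteq\g(i)$ for $i\leq1$. For $i\geq2$ put
\begin{equation}\label{eq:dual}
L(i)\coloneqq\{X\in\g(i)\mid B(f,[X,L(2-i)])\subseteq\fo\}.
\end{equation}
This is a lattice because $\ad f$ is injective on $\g(i)$. Let $L\coloneqq\bigoplus_iL(i)$. Let $t_n\in G$ be the value at $\varpi^{3n}$ of the cocharacter defined by $h$ (or a lift of it), so that $t_n$ acts on $\g(i)$ by $\varpi^{3ni}$. Define
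\[
L_n\coloneqq\Ad(t_n)^{-1}L,\qquad
\Lambda_n\coloneqq\varpi^nL(1)\oplus\bigoplus_{i\neq1}\varpi^{3n(1-i)}L(i).
\]
Then $\varpi^{4n}L_n\subseteq\Lambda_n\subseteq\varpi^{3n}L_n$. As $n$ grows, $\Lambda_n\cap\fn$ increases to $\fn$ and $\Lambda_n\cap\g(\leq1)$ decreases to zero.

Below, $c$ stands for constants independent of $n$, and we say that $X$ has \emph{order} $m$ if $X\in\varpi^{m-c}L_n$. If $X$ and $Y$ have orders $m$ and $m'$, then $[X,Y]$ has order $m+m'$ and $B(X,Y)\in\varpi^{m+m'-c}\fo$. The element $f$ has order $-6n$. For large $n$ and $X,Y\in\Lambda_n$, the Campbell-Hausdorff formula gives
\begin{equation}\label{eq:bch}
\log(\exp X\exp Y)=X+Y+\tfrac12[X,Y]+(\text{a term of order }9n).
\end{equation}
Hence $K_n\coloneqq\exp\Lambda_n$ is an open compact subgroup. Put $N_n\coloneqq\exp(\Lambda_n\cap\fn)$. Since $[\Lambda_n,\Lambda_n]\subseteq\varpi^{2n-c}\Lambda_n$, successive approximation gives
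\begin{equation}\label{eq:factor}
K_n=N_n\cdot\exp(\Lambda_n\cap\g(\leq1)).
\end{equation}

For $X\in\g$ let $X_+$, $X_1$ and $X_-$ be its components in $\g(\geq2)$, $\g(1)$ and $\g(\leq0)$. We fix an integer $\kappa$, large enough for the next two proofs, and put $S_n\coloneqq\varpi^{\kappa-6n}L_n$. For $s\in S_n$ and $X\in\Lambda_n$ define
\[
\theta_{n,s}(\exp X)\coloneqq\psi\bigl(B(f+s,X)-\tfrac12B(f,[X_+,X_-])\bigr).
\]
The quadratic term matters only when $p=2$.

\begin{lemma}
For large $n$ and all $s\in S_n$, the function $\theta_{n,s}$ is a character of $K_n$.
\end{lemma}
\begin{proof}
Substitute \eqref{eq:bch} into the definition. Terms of order $9n$ pair with $f+s$ into $\varpi^{3n-c}\fo$, so they do not contribute. Neither do $\frac12B(s,[X,Y])\in\varpi^{\kappa-c}\fo$ and $\frac12B(f,[X_1,Y_1])\in\varpi^{2n-c}\fo$. The failure of multiplicativity is therefore the value of $\psi$ at
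\[
\tfrac12B\bigl(f,[X_+,Y_-]+[X_-,Y_+]\bigr)-\tfrac12B\bigl(f,[X_+,Y_-]+[Y_+,X_-]\bigr)=B(f,[X_-,Y_+]).
\]
This lies in $\fo$ by \eqref{eq:dual}.
\end{proof}

Let $\pi^{(n,s)}$ be the $\theta_{n,s}$-eigenspace of $K_n$ in $\pi$, and let $Q_{n,s}$ be the projection onto it given by averaging over $K_n$. In the same way, let $P_n$ be the projection onto the $\psi_f$-eigenspace of $N_n$.

\begin{lemma}\label{lem:vanish}
Fix $k\geq1$ and let $n$ be large. Let $s\in S_n$, with $s=0$ if $k>1$. Then
\[
Q_{n,s}\,\pi(u)\,Q_{n,s}=0\qquad\text{for all }u\in N_{n+k}\setminus N_n.
\]
\end{lemma}
\begin{proof}
Write $u=\exp X$. Then $X$ has order $3n$, with a constant depending on $k$. For $Y\in\Lambda_n$ we have $\Ad(u)Y=Y+[X,Y]$ up to a term of order $9n$. So $u$ normalizes $K_n$, and the estimates of the previous proof give
\[
\theta_{n,s}(u\exp(Y)u^{-1})=\theta_{n,s}(\exp Y)\,\psi(B(f,[X,Y])).
\]
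For some $i\geq2$ the component of $X$ in $\g(i)$ is not in $\Lambda_n$. By \eqref{eq:dual} there is $Y\in\Lambda_n\cap\g(2-i)$ for which the last factor is not $1$. Thus $\pi(u)$ maps $\pi^{(n,s)}$ to the eigenspace of a different character of $K_n$.
\end{proof}

\begin{proposition}\label{prop:approx}
There is an integer $n_0$ such that the following hold for every $\pi$.
\begin{enumerate}[(i)]
\item If $n\geq n_0$ and $s\in S_n\cap\g(\geq0)$, then $\pi^{(n,s)}\to\pi_{\fn,f}$ is injective.
\item If $v\in\pi$ is fixed by an open subgroup $K$, then $P_nv\in\pi^{(n,0)}$ for all $n$ beyond a bound depending only on $K$.
\end{enumerate}
In particular, every element of $\pi_{\fn,f}$ comes from $\pi^{(n,0)}$ for all large $n$.
\end{proposition}
\begin{proof}
For (i), note that $S_n\cap\g(\geq0)$ increases with $n$, and that $\theta_{n,s}=\psi_f$ on $N_n$ because $B(s,\fn)=0$. Let $0\neq v\in\pi^{(n,s)}$. The characters $\theta_{n,s}$ and $\theta_{n+1,s}$ agree on the group $J=\exp(\Lambda_n\cap\Lambda_{n+1})$, and $K_{n+1}=N_{n+1}J$ by \eqref{eq:factor}. Therefore
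\[
P_{n+1}v=Q_{n+1,s}v\in\pi^{(n+1,s)}.
\]
Lemma \ref{lem:vanish} gives $Q_{n,s}P_{n+1}v=[N_{n+1}:N_n]^{-1}v$, so $P_{n+1}v\neq0$. Since $P_{m+1}P_m=P_{m+1}$, induction shows that $P_mv\neq0$ for all $m\geq n$. The kernel of $\pi\to\pi_{\fn,f}$ is the union of the kernels of the $P_m$, which proves (i).

For (ii), take $n$ so large that $\exp(\Lambda_n\cap\g(\leq1))\subseteq K$. The character $\theta_{n,0}$ is trivial on this set, so $K_n=N_n(K\cap\ker\theta_{n,0})$ and $P_nv=Q_{n,0}v$. Finally, $v$ and $P_nv$ have the same image in $\pi_{\fn,f}$.
\end{proof}

\begin{corollary}\label{cor:separate}
If a family of $G$-maps $\pi\to\tau_i$ has zero common kernel, then so does the family of maps $\Wh_O(\pi)\to\Wh_O(\tau_i)$.
\end{corollary}
\begin{proof}
A nonzero element of $\pi_{\fn,f}$ comes from some $v\in\pi^{(n,0)}$ with $n\geq n_0$. For some $i$ the image of $v$ in $\tau_i^{(n,0)}$ is nonzero, and it stays nonzero in $(\tau_i)_{\fn,f}$. Now use the functorial isomorphism $\pi_{\fn,f}\cong\omega\otimes\Wh_O(\pi)$.
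\end{proof}

\subsection{Passing to smaller orbits}
The parameter $s$ allows us to compare different orbits.

\begin{theorem}\label{thm:closed}
Let $\pi$ be any representation of $G$. If $O\leq O'$ and $\Wh_{O'}(\pi)\neq0$, then $\Wh_O(\pi)\neq0$.
\end{theorem}
\begin{proof}
The centralizer $\g^e$ of $e$ lies in $\g(\geq0)$ and is a complement to $[\g,f]$. So the map $G\times\g^e\to\g$ given by $(g,s)\mapsto\Ad(g)(f+s)$ is a submersion near $(1,0)$. We can therefore choose $s_0\in\g^e\cap\varpi^\kappa L$ such that $f'\coloneqq f+s_0$ lies in $O'$ and the map is a submersion at $(1,s_0)$. Put $\sigma_n\coloneqq\varpi^{-6n}\Ad(t_n)^{-1}$. This operator fixes $f$, preserves $\g(\geq0)$ and maps $\varpi^\kappa L$ onto $S_n$.

Let $L'$, $t_n'$ and $\theta'_{n,0}$ be the objects attached to a triple containing $f'$, and choose $b\geq0$ with $\varpi^bL\subseteq L'$. By Proposition \ref{prop:approx}, the character $\theta'_{n,0}$ occurs in $\pi$ for all large $n$. Translate an eigenvector by $t_n^{-1}t_n'$. The quadratic term does not contribute on elements of order $4n$, so we obtain a nonzero vector on which $J_n\coloneqq\exp(\varpi^{4n+b}L_n)$ acts by
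\[
\exp X\mapsto\psi(B(\sigma_nf',X)).
\]
This is the restriction of $\theta_{n,\sigma_ns_0}$ to $J_n$. By \eqref{eq:bch}, $J_n$ is normal in $K_n$ and $K_n/J_n\cong\Lambda_n/\varpi^{4n+b}L_n$ is abelian. It follows that $\pi$ contains a character $\theta_{n,\sigma_n(s_0+Z)}$ of $K_n$, where $\sigma_nZ$ has order $-4n$. This means that $Z\in\varpi^{2n-c}L$.

For large $n$ the implicit function theorem gives
\[
f+s_0+Z=\Ad(g)(f+s_1),\qquad g\in\exp(\varpi^{2n-c}L),\quad s_1\in\g^e\cap\varpi^\kappa L.
\]
Let $g_n\coloneqq t_n^{-1}gt_n$. For $X\in\Lambda_n$ the difference $\Ad(g_n)X-X$ has order $5n$. Hence $g_n$ normalizes $K_n$ and changes the quadratic term by an element of $\varpi^{2n-c}\fo$. We get
\[
\theta_{n,\sigma_n(s_0+Z)}(g_n\exp(X)g_n^{-1})=\theta_{n,\sigma_ns_1}(\exp X).
\]
So $\pi^{(n,\sigma_ns_1)}\neq0$, and Proposition \ref{prop:approx}(i) shows that $\pi_{\fn,f}\neq0$.
\end{proof}

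\begin{corollary}\label{cor:closed}
Let $G$ be linear and let $\pi$ be irreducible. Then $\Wh_O(\pi)\neq0$ if and only if $O\leq O'$ for some $O'\in\WF(\pi)$.
\end{corollary}
\begin{proof}
Combine Theorems \ref{thm:mw} and \ref{thm:closed}.
\end{proof}

\section{Whittaker quotients of unitary representations}\label{sec:unitary}
In this section we put an inner product on $\Wh_O(\pi)$. For a regular orbit it is given by the stable integral of Lapid and Mao \cite{lapidmao}.

Let $C$ be the centralizer of $(e,h,f)$ in $G$. Let $H$ be a group of the same kind as $G$, with a continuous proper homomorphism $H\to C$. Assume that $\omega$ has been extended to a unitary representation of $H\ltimes U$. Then $H$ acts smoothly on $\Wh_O(\pi)$, in such a way that $\pi_{\fn,f}\cong\omega\otimes\Wh_O(\pi)$ is $H$-equivariant.

\begin{theorem}\label{thm:unitary}
If $\pi$ is a unitary representation of $G$, then $\Wh_O(\pi)$ is a unitary representation of $H$. If $\pi$ is tempered, then so is $\Wh_O(\pi)$.
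\end{theorem}
\begin{proof}
For $v,w\in\pi$ and an open compact subgroup $N'\leq N$ put
\[
I(N';v,w)\coloneqq\int_{N'}\langle\pi(u)v,w\rangle\,\psi_f(u)^{-1}\,du.
\]
Fix $k$ and suppose that $N_n\subseteq N'\subseteq N_{n+k}$. The integral is unchanged if we replace $v$ and $w$ by $P_nv$ and $P_nw$. For large $n$ these vectors lie in $\pi^{(n,0)}$, and Lemma \ref{lem:vanish} gives
\begin{equation}\label{eq:stable}
I(N';v,w)=I(N_n;v,w)=\vol(N_n)\langle P_nv,P_nw\rangle.
\end{equation}
In particular $I(N_n;v,w)$ is eventually equal to a constant $(v,w)$. The point from which this holds depends only on an open subgroup fixing $v$ and $w$. By \eqref{eq:stable}, the form $(\cdot,\cdot)$ descends to a positive definite form on $\pi_{\fn,f}$.

Let $g$ be an element of $C$ or of $U$. Conjugation by $g$ preserves $\psi_f$. It also preserves the Haar measure on $N$, since each $\g(i)$ has a non-degenerate $C$-invariant bilinear form. There is a $k$ such that $N_{n-k}\subseteq g^{-1}N_ng\subseteq N_{n+k}$ for all large $n$. Indeed, $C$ preserves the grading, and each element of $U$ normalizes $N_n$ for large $n$. So \eqref{eq:stable} shows that $(\cdot,\cdot)$ is $g$-invariant. By Schur's lemma it is the tensor product of the form on $\omega$ and an $H$-invariant inner product on $\Wh_O(\pi)$.

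We now consider matrix coefficients. Fix a unit vector $x\in\omega$. As $\omega$ is irreducible and admissible, some $\alpha\in C_c^\infty(U)$ acts on $\omega$ as the orthogonal projection onto $\C x$. For $y\in H$ choose $\alpha_y\in C_c^\infty(U)$ with $\omega(\alpha_y)x=\omega(y)x$. Let $v\in\pi$ be fixed by an open compact subgroup $K$. The image of $\pi(\alpha)v$ in $\pi_{\fn,f}$ has the form $x\otimes w_v$, and every vector of $\Wh_O(\pi)$ arises in this way for some $K$ and $v$. We have
\[
\langle yw_v,w_v\rangle=I\bigl(N_n;\pi(y)\pi(\alpha)v,\pi(\alpha_y)\pi(\alpha)v\bigr)
\]
for an $n$ depending only on $y$ and $K$. Thus
\begin{equation}\label{eq:universal}
\langle yw_v,w_v\rangle=\int_G\langle\pi(g)v,v\rangle\,d\beta_{y,K}(g),
\end{equation}
where $\beta_{y,K}$ is a measure with compact support in the coset $Uy\subseteq G$. This measure is independent of $\pi$ and $v$. Moreover, $w_v$ is fixed by an open subgroup of $H$ depending only on $K$.

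Take first the regular representation on $C_c^\infty(G)$. Its matrix coefficients have compact support. Since $CU$ is closed in $G$ and $H\to C$ is proper, \eqref{eq:universal} is then a compactly supported positive definite function of $y$. Such a function is a matrix coefficient of $L^2(H)$ by \cite[13.8.6]{dixmier}.

Now let $\pi$ be tempered. Then $\langle\pi(g)v,v\rangle$ is a limit, uniformly on compact sets, of finite sums of diagonal matrix coefficients of vectors in $C_c^\infty(G)$. After averaging we may take these vectors to be $K$-fixed. By \eqref{eq:universal}, the function $\langle yw_v,w_v\rangle$ is a pointwise limit of sums of diagonal matrix coefficients of $L^2(H)$. All these functions are invariant under one open subgroup, so the convergence is uniform on compact sets. Hence $\Wh_O(\pi)$ is tempered.
\end{proof}

From now on dimensions take values in $\{0,1,\dots,\infty\}$, with $0\cdot\infty=0$.

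\begin{proposition}\label{prop:sum}
Let $D$ be a unitary representation of $G$ of countable dimension. Then
\[
\dim\Wh_O(D)=\sum_\tau\dim\Hom_G(D,\tau)\cdot\dim\Wh_O(\tau),
\]
where $\tau$ runs over the classes of irreducible unitary representations. If $D$ is tempered, the same holds with $\tau$ running over the tempered ones only.
\end{proposition}
\begin{proof}
Take finitely many pairwise non-isomorphic irreducible $\tau$, and for each of them finitely many linearly independent maps $D\to\tau$. The resulting map from $D$ to the direct sum of the targets is surjective. As $\Wh_O$ is exact, the left side is at least the right side.

For the other inequality it suffices, by Corollary \ref{cor:separate}, to show that the maps $D\to\tau$ have zero common kernel. We use the Gelfand-Kostyuchenko argument, as in \cite{bernstein}. Write the completion of $D$ as a direct integral $\int^\oplus\mathcal H_\xi\,d\xi$ of irreducible Hilbert space representations. Almost all $\mathcal H_\xi$ are weakly contained in this completion, so they are tempered if $D$ is. The smooth vectors of $\mathcal H_\xi$ form an irreducible representation $\tau_\xi$.

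Represent each vector in a basis of $D$ by a measurable section. This gives linear maps $D\to\mathcal H_\xi$. Each basis vector is fixed by an open subgroup, which is separable and has countable index. So equivariance of these maps amounts to countably many identities, each valid almost everywhere. For almost all $\xi$ we thus have a $G$-map $D\to\tau_\xi$. A vector killed by all of these maps has norm zero.
\end{proof}

\section{Whittaker quotients for classical groups}\label{sec:classical}
In this section we compute $\Wh_O$ by removing the rows of $O$ one at a time. Let $V$ be a non-degenerate quadratic or symplectic space over $E=F$, or a non-degenerate hermitian space over a quadratic extension $E$ of $F$. Let $G$ be $SO(V)$, $Sp(V)$ or $U(V)$, and let $B$ be the trace form. For the induction we also allow the metaplectic group $G=Mp(V)$, whose representations are always taken to be genuine.

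\subsection{Descent}
A \emph{hook} is a non-degenerate subspace $V_1\neq0$ of $V$, together with an $\mathfrak{sl}_2$-triple $(e_1,h_1,f_1)$ in $\g$ acting irreducibly on $V_1$ and by zero on $V'\coloneqq V_1^\perp$. Let $O_1$ be the orbit of $f_1$. If $\dim V_1$ is odd, then $\g(1)=0$ and we let the isometries of $V'$ act trivially on the line $\omega$. If $\dim V_1$ is even, then $\g(1)\cong V'$ and we extend $\omega$ by the Weil representation. In the unitary case this uses a fixed character $\mu$ of $E^\times$ extending the quadratic character $\omega_{E/F}$ of $F^\times$.

\begin{definition}
The \emph{descent} of $\pi$ along the hook is $D(\pi)\coloneqq\Wh_{O_1}(\pi)$. It is a representation of the group
\[
G'=SO(V'),\ U(V'),\ Mp(V'),\ Sp(V')\quad\text{for}\quad G=SO(V),\ U(V),\ Sp(V),\ Mp(V)
\]
respectively.
\end{definition}

The space $\Hom_{G'}(D(\pi),\tau)$ is the space of Bessel or Fourier-Jacobi functionals on $\pi\otimes\tau^\vee$ defined in \cite[\S12]{ggp}.

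\begin{theorem}\label{thm:multone}
If $\pi$ and $\tau$ are irreducible, then $\dim\Hom_{G'}(D(\pi),\tau)\leq1$.
\end{theorem}
\begin{proof}
See \cite{agrs}, \cite{waldVariant} and \cite{sun} for the basic cases, and \cite[\S\S15--16]{ggp} for the reduction to them.
\end{proof}

The next lemma is a local form of a composition rule that goes back to \cite{grs}. Its proof uses the deformation technique of \cite{ggs1}.

\begin{lemma}\label{lem:stages}
Fix a hook. Let $(e',h',f')$ be a triple in the Lie algebra $\g'$ of $G'$ whose Jordan blocks have size at most $\dim V_1$. Let $O'$ be the $G'$-orbit of $f'$ and let $O$ be the $G$-orbit of $f=f_1+f'$. Then for every $\pi$ we have
\[
\Wh_O(\pi)\cong\Wh_{O'}(D(\pi)).
\]
\end{lemma}
\begin{proof}
Let $\g(i,j)$ be the joint eigenspaces of $(\ad h_1,\ad h')$. Choose a Lagrangian $\fl_1\subseteq\g(1,0)$ for $B(f_1,[\cdot,\cdot])$ and a Lagrangian $\fl'\subseteq\g'(1)$ for $B(f',[\cdot,\cdot])$. Put $\fn'\coloneqq\g'(\geq2)\oplus\fl'$. For real $0<t\leq1$ define
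\[
\fa_t\coloneqq\fn'+\fl_1+\bigoplus_{i+tj>1}\g(i,j),\qquad
\fw_t^\pm\coloneqq\bigoplus_{i+tj=1,\ \pm j>0}\g(i,j).
\]
The spaces $\fw_t^\pm$ vanish for all but finitely many $t$. Just below $t$ the algebra $\fa_\bullet$ equals $\fa_t+\fw_t^-$, and just above $t$ it equals $\fa_t+\fw_t^+$.

The form $B(f_1,[\cdot,\cdot])$ pairs $\fw_t^+$ with $\fw_t^-$. Its kernels on these spaces are their intersections with the centralizer of $f_1$. On $\fw_t^-$ we have $i>1$, so the kernel is zero. To find the kernel on $\fw_t^+$, decompose $\g$ into $\g'$, the Lie algebra attached to $V_1$, and $\Hom_E(V_1,V')$. On the second summand $j=0$. On the third, vectors centralizing $f_1$ have $i=1-\dim V_1$ and $j\leq\dim V_1-1$, so that $i+tj\leq0$. Hence the kernel on $\fw_t^+$ is $\fw_t^+\cap\g'=\g'(1/t)$.

Let $t<1$ and put $\fb_t\coloneqq\fa_t+\fw_t^++\fw_t^-$. Then $[\fb_t,\fb_t]\subseteq\fa_t$. We claim that $B(f',[\fb_t,\fb_t])=0$. The functional $B(f',\cdot)$ is supported where $i+tj=2t<2$, so it kills brackets of two elements with $i+tj\geq1$. For $X\in\fn'$ and $Y\in\fb_t$, the value $B(f',[X,Y])$ depends only on the orthogonal projection of $Y$ to $\g'$. That projection lies in $\fn'$, so the value is zero and the claim follows.

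Since $\g'(1/t)\subseteq\fn'$, we conclude that $\fa_t$ is the radical of $B(f,[\cdot,\cdot])$ on $\fb_t$, and that $\fw_t^+$ and $\fw_t^-$ give Lagrangians of $\fb_t/\fa_t$. By Lemma \ref{lem:svn}, the space $\pi_{\fa_t,f}$ is the same up to isomorphism for all $t<1$ with $\fw_t^\pm=0$. It remains to identify it at the two ends.

For $t$ close to $1$, the algebra $\fa_t$ is the sum of $\bigoplus_{i+j\geq2}\g(i,j)$ and the isotropic subspace $\fw_1^-\oplus\fl_1\oplus\fl'$ of $\bigoplus_{i+j=1}\g(i,j)$. This subspace is Lagrangian because $\dim\fw_1^+=\dim\fw_1^-+\dim\g'(1)$. So $\pi_{\fa_t,f}\cong\Wh_O(\pi)$.

For $t$ close to $0$, the algebra $\fa_t$ is the sum of $\fn'$ and the ideal
\[
\fl\coloneqq\fl_1\oplus\bigoplus_{j>0}\g(1,j)\oplus\bigoplus_{i\geq2}\g(i,j).
\]
Lemma \ref{lem:svn} gives $\pi_{\fl,f_1}\cong\omega_{\fl,f_1}\otimes D(\pi)$, where $\omega_{\fl,f_1}$ is a line. The group $\exp\fn'$ acts on this line by a smooth character. That character is invariant under the cocharacter of $h'$, which contracts $\fn'$, so it is trivial. Hence $\pi_{\fa_t,f}\cong D(\pi)_{\fn',f'}\cong\Wh_{O'}(D(\pi))$.
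\end{proof}

\subsection{Chains}
We call a partition \emph{good} if all its parts are odd in the orthogonal case, or all are even in the symplectic case. In the unitary case every partition is good. An orbit is good if its Jordan type is.

Let $O$ be good, of type $\lambda=(\lambda_1\geq\dots\geq\lambda_r>0)$. The multiplicity spaces of a triple for $O$ acting on $V$ are quadratic or hermitian, and can be diagonalized. So we can fix an orthogonal decomposition $V=V_1\oplus\dots\oplus V_r$ into irreducible summands with $\dim V_i=\lambda_i$. Each $V_i$ is a hook in $V_i\oplus\dots\oplus V_r$. This gives groups $G=G_0,G_1,\dots,G_r$ and descent functors $D_i$ from $G_{i-1}$ to $G_i$.

\begin{definition}
An \emph{$O$-chain} for $\pi$ is a sequence $\pi=\pi_0,\pi_1,\dots,\pi_r$ of isomorphism classes in which each $\pi_i$ with $i\geq1$ is an irreducible quotient of $D_i(\pi_{i-1})$. The chain is unitary, or tempered, if $\pi_1,\dots,\pi_r$ are.
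\end{definition}

\begin{theorem}\label{thm:count}
Let $O$ be good and let $\pi$ be irreducible and unitary. Then $\dim\Wh_O(\pi)$ is the number of unitary $O$-chains for $\pi$. If $\pi$ is tempered, it is also the number of tempered $O$-chains.
\end{theorem}
\begin{proof}
We use induction on $r$. For $r=0$ both numbers are $1$. Otherwise let $O'$ be the orbit given by $V_2\oplus\dots\oplus V_r$. The representation $D_1(\pi)$ has countable dimension. By Theorem \ref{thm:unitary} it is unitary, and it is tempered if $\pi$ is. Lemma \ref{lem:stages}, Proposition \ref{prop:sum} and Theorem \ref{thm:multone} give
\[
\dim\Wh_O(\pi)=\dim\Wh_{O'}(D_1(\pi))=\sum_{\pi_1}\dim\Wh_{O'}(\pi_1),
\]
where $\pi_1$ runs over the irreducible unitary, respectively tempered, quotients of $D_1(\pi)$. Now apply the induction hypothesis to each $\pi_1$.
\end{proof}

\begin{remark}
For anisotropic $V$ and $O=\{0\}$, this is the count of a Gelfand-Tsetlin basis of the finite-dimensional representation $\pi$.
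\end{remark}

\begin{corollary}\label{cor:rational}
Let $\pi$ be an irreducible tempered representation of $SO(V)$, $Sp(V)$ or $U(V)$.
\begin{enumerate}[(i)]
\item A good orbit $O$ lies in the closure of a member of $\WF(\pi)$ if and only if $\pi$ has a tempered $O$-chain.
\item The set $\WF(\pi)$ consists of the maximal ones among the good orbits $O$ for which $\pi$ has a tempered $O$-chain.
\item For $O\in\WF(\pi)$, the coefficient $c_O(\pi)$ is the number of these chains.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem \ref{thm:count}, Corollary \ref{cor:closed} and Theorem \ref{thm:mw}, we only need to know that every $O\in\WF(\pi)$ is good. This goes back to M\oe glin \cite{moeglin}, and here is a proof for all $p$. If $O$ is not good, some multiplicity space is symplectic, so $C$ contains $SL_2(F)$. By Theorems \ref{thm:mw} and \ref{thm:unitary}, $\Wh_O(\pi)$ is then a nonzero finite-dimensional tempered representation of a double cover of $SL_2(F)$. This is impossible, because that group is not amenable.
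\end{proof}

\section{The canonical dimension of tempered representations}\label{sec:main}
In this section we express the existence of chains through root numbers. Our reference for the local Langlands correspondence is \cite[\S\S8--11]{ggp}.

\subsection{Parameters and root numbers}
By a \emph{parameter} we mean a tempered representation $\phi$ of $W_E\times SL_2(\C)$ which is self-dual (if $E=F$) or conjugate-self-dual (if $E\neq F$) of a given sign. Consider the $\mathbb F_2$-vector space with basis the distinct irreducible summands of $\phi$ that are (conjugate-)self-dual of that same sign. We view its elements as representations. Let $A_\phi$ be this space if $E\neq F$, and its subspace of even-dimensional elements if $E=F$.

Let $z\in F^\times$ and let $\phi'$ be a parameter of the opposite sign. We define characters of $A_\phi$ by
\begin{align*}
\eta_z(a)&\coloneqq\det(a)(z),&\eps_{\phi'}(a)&\coloneqq\eps(\tfrac12,a\otimes\phi',\psi)\det(\phi')(-1)^{\dim(a)/2}&&\text{if }E=F,\\
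\eta_z(a)&\coloneqq\omega_{E/F}(z)^{\dim a},&\eps_{\phi'}(a)&\coloneqq\eps(\tfrac12,a\otimes\phi'^\vee,\psi_E)&&\text{if }E\neq F.
\end{align*}
Here $\psi_E$ is a nontrivial character of $E/F$. For characters of $A_\phi$ we write $\chi\equiv\chi'$ if $\chi=\chi'\eta_z$ for some $z$.

The Langlands correspondence attaches to an irreducible tempered $\pi$ a parameter $\phi_\pi$ and a character $\chi_\pi$ of $A_{\phi_\pi}$. If $\dim V=n$, then $\phi_\pi$ has the following form.
\[
\begin{array}{|c|c|c|c|c|c|}\hline
&U(V)&SO(V),\ n\text{ odd}&SO(V),\ n\text{ even}&Sp(V)&Mp(V)\\\hline
\text{dimension}&n&n-1&n&n+1&n\\\hline
\text{sign}&(-1)^{n-1}&-&+&+&-\\\hline
\end{array}
\]
For the linear groups, a change of normalization multiplies $\chi_\pi$ by some $\eta_z$. For $Mp(V)$, both $\phi_\pi$ and $\chi_\pi$ depend on an additive character. The following notion absorbs the twists that occur in the Fourier-Jacobi cases.

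\begin{definition}
The \emph{labels} of $\pi$ are the following pairs.
\begin{enumerate}[(i)]
\item For $SO(V)$, the pair $(\phi_\pi,\chi_\pi)$.
\item For $U(V)$ and $Sp(V)$, the pairs $(\phi_\pi\otimes\nu,\chi_\pi)$ with $\nu$ a (conjugate-)self-dual character of $E^\times$.
\item For $Mp(V)$, the pairs $(\phi_\pi,\ a\mapsto\chi_\pi(a)\eps(\frac12,a,\psi))$, where $(\phi_\pi,\chi_\pi)$ is taken with respect to any nontrivial additive character.
\end{enumerate}
\end{definition}

\begin{theorem}[Gan-Gross-Prasad conjecture]\label{thm:ggp}
Let $\pi$ be irreducible and tempered with label $(\phi,\chi)$. Let $1\leq l\leq\dim V$, with $l$ odd in the orthogonal case and even in the symplectic case. Consider hooks with $\dim V_1=l$, and let $d$ be the dimension of a parameter of the corresponding groups $G'$.
\begin{enumerate}[(i)]
\item Every irreducible tempered quotient of $D(\pi)$ has a label $(\phi',\chi')$, with $\phi'$ of sign opposite to $\phi$, such that $\chi\equiv\eps_{\phi'}$ and $\chi'\equiv\eps_\phi$.
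\item Let $\phi'$ be a parameter of dimension $d$ and of sign opposite to $\phi$, such that $\chi\equiv\eps_{\phi'}$. Then there is a hook for which $D(\pi)$ has an irreducible tempered quotient with a label $(\phi',\chi')$ satisfying $\chi'\equiv\eps_\phi$.
\end{enumerate}
\end{theorem}
\begin{proof}
This is a reformulation of \cite[Conjectures 17.1 and 17.3]{ggp}, which are proved in \cite{waldGP}, \cite{bp}, \cite{ganichino} and \cite{atobe}; see also \cite[Theorem 19.1]{ggp}. We explain the translation.

The isometry class of $V_1$ with its triple is given by a scalar $z\in F^\times$. Fix $z$, and fix Langlands parameters for the two groups. The cited results say that, among the members of the two Vogan packets living on spaces $V_1\oplus V'$ and $V'$, exactly one pair has a nonzero functional. (On an even quadratic space we identify representations conjugate under the full orthogonal group.) In a normalization determined by $z$, the characters of this pair are the characters $\eps$ defined above, up to factors $\eta_{\pm1}$ and two modifications.

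In the unitary Fourier-Jacobi case, one parameter is twisted by $\mu$. In the symplectic case, the trivial representation is added to the orthogonal parameter when the metaplectic character is computed. Both modifications are built into the labels. Passing from $\tau^\vee$ to $\tau$ replaces the labels by their duals up to $\equiv$. This is \cite{kaletha} for linear groups, and for $Mp(V')$ it amounts to inverting the additive character.

The two congruences are preserved when both labels are twisted by the same $\nu$. This is clear if $E\neq F$. If $E=F$, then
\[
\eps_{\phi'\otimes\nu}(a\otimes\nu)=\eps_{\phi'}(a)\,\nu(-1)^{\dim(\phi')\dim(a)/2}.
\]
The last factor can be nontrivial only for the metaplectic member of a pair. It is then exactly the change of label under a change of additive character \cite[Theorem 1.5]{gansavin}. This gives (i).

For (ii) we have to choose $z$. If $G$ is unitary, symplectic or even orthogonal, multiplying $z$ by $z'$ changes the normalized character of $\pi$ by $\eta_{z'}$ (see \cite[\S\S9--10]{ggp}, \cite{kaletha} and \cite{atobegan}). We choose $z$ so that this character is the distinguished one. In the other two cases all $\eta_z$ are trivial on $A_\phi$. For odd orthogonal $G$ we choose $z$ so that the discriminant of $V'$ corresponds to $\det\phi'$. For metaplectic $G$ we choose $z$ so that the parameter of $\pi$ becomes $\phi\otimes\det\phi'$, and we use $\phi'\otimes\det\phi'$ as the parameter for $Sp(V')$. In each case $\pi$ is the first member of the distinguished pair.
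\end{proof}

\subsection{Ladders}
Now let $G$ be $SO(V)$, $Sp(V)$ or $U(V)$, and let $\Phi^+$ be a set of positive roots of $G$ over $\overline F$. For a good partition $\lambda=(\lambda_1\geq\dots\geq\lambda_r>0)$ of $n=\dim V$, put $n_i\coloneqq\lambda_{i+1}+\dots+\lambda_r$ and
\[
d_i\coloneqq\begin{cases}
n_i&\text{for }U(V),\\
2\lfloor n_i/2\rfloor&\text{for }SO(V),\\
n_i\ (i\text{ odd}),\quad n_i+1\ (i\text{ even})&\text{for }Sp(V).
\end{cases}
\]
We write $\rk\phi$ for $\dim\phi$ if $E\neq F$ and for $\lfloor\dim(\phi)/2\rfloor$ if $E=F$.

\begin{definition}
A \emph{ladder of shape $\lambda$} for $(\phi,\chi)$ is a sequence $\phi=\phi_0,\phi_1,\dots,\phi_r$ of parameters of alternating signs, with $\dim\phi_i=d_i$, such that
\[
\chi\equiv\eps_{\phi_1}\text{ on }A_{\phi_0}\qquad\text{and}\qquad
\eps_{\phi_{i-1}}\equiv\eps_{\phi_{i+1}}\text{ on }A_{\phi_i}\text{ for }0<i<r.
\]
\end{definition}

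\begin{theorem}[Main theorem]\label{thm:main}
Let $\pi$ be an irreducible tempered representation of $SO(V)$, $Sp(V)$ or $U(V)$. Let $(\phi,\chi)$ be its enhanced Langlands parameter, or any other label.
\begin{enumerate}[(i)]
\item A good partition is the Jordan type of an orbit in the closure of a member of $\WF(\pi)$ if and only if it is the shape of a ladder for $(\phi,\chi)$.
\item The geometric wavefront set of $\pi$ consists of the shapes of ladders that are maximal in the dominance order.
\item We have
\[
\cdim(\pi)=|\Phi^+|-\min\sum_{i=1}^r\rk\phi_i,
\]
where the minimum is over all ladders for $(\phi,\chi)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that $\pi$ has a tempered $O$-chain, with $O$ of type $\lambda$. Repeated use of Theorem \ref{thm:ggp}(i) gives labels $(\phi_i,\chi_i)$ of the $\pi_i$ with $\chi_{i-1}\equiv\eps_{\phi_i}$ and $\chi_i\equiv\eps_{\phi_{i-1}}$. So the $\phi_i$ form a ladder of shape $\lambda$.

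Conversely, take a ladder of shape $\lambda$. Suppose we have found $\pi_{i-1}$ with a label $(\phi_{i-1},\chi_{i-1})$ such that $\chi_{i-1}\equiv\eps_{\phi_i}$, as is the case for $i=1$. Theorem \ref{thm:ggp}(ii) gives a hook $V_i$ of dimension $\lambda_i$ and an irreducible tempered quotient $\pi_i$ of the descent. It has a label $(\phi_i,\chi_i)$ with $\chi_i\equiv\eps_{\phi_{i-1}}$, and the ladder condition lets us continue. The sum of the resulting triples defines an orbit $O$ of type $\lambda$, and the $\pi_i$ form a tempered $O$-chain.

Parts (i) and (ii) now follow from Corollary \ref{cor:rational}. For (iii), recall that the centralizer in $\mathfrak{gl}_n$ of a nilpotent element of type $\lambda$ has dimension $m=n+2\sum_{i\geq1}n_i$. For good $\lambda$, the centralizer in $\g$ has dimension $m$, $(m-r)/2$ or $m/2$ in the unitary, orthogonal and symplectic cases respectively. Each of these equals the absolute rank of $G$ plus $2\sum_{i\geq1}\rk\phi_i$. In the orthogonal case this uses $n_i\equiv r-i\pmod2$. Hence
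\[
\tfrac12\dim O=|\Phi^+|-\sum_{i\geq1}\rk\phi_i,
\]
and (iii) follows from \eqref{eq:cdim}.
\end{proof}

\begin{corollary}\label{cor:generic}
Corollary \ref{cor:rational} and Theorem \ref{thm:main} hold for every irreducible $\pi$ with generic Langlands parameter, if we allow $\phi_0$ to be non-tempered.
\end{corollary}
\begin{proof}
Such a $\pi$ is a full standard module $\delta_1|\cdot|^{s_1}\times\dots\times\delta_k|\cdot|^{s_k}\rtimes\sigma$, and the Gan-Gross-Prasad conjecture holds for it (see \cite{mwGP}, \cite{ganichino} and \cite{atobe}). Replace the $s_j$ by imaginary numbers in general position. We get an irreducible tempered representation $\pi'$ with the same restriction to an open compact subgroup, and hence with the same coefficients $c_O$.

The group $A_\phi$ and the character $\chi$ do not change. The parameter changes only by unramified twists of summands that occur together with their (conjugate) duals, and this does not affect $\eps_\phi$. So $\pi$ and $\pi'$ have the same ladders, and their descents have the same irreducible tempered quotients.
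\end{proof}

\begin{remark}
Chains with non-tempered members give no further orbits, since any $O$-chain forces $\Wh_O(\pi)\neq0$ by Lemma \ref{lem:stages}. It therefore makes no difference whether descents are taken through tempered or through generic parameters.
\end{remark}

\section{Wavefront sets that are not equidimensional}\label{sec:example}
In this section we work out the main theorem for a family of supercuspidal representations. For earlier examples of geometric wavefront sets with several orbits, see \cite{tsai1} and \cite{tsai2}.

Let $q\geq3$, let $E/F$ be unramified and let $\mu$ be the unramified quadratic character of $E^\times$. We write $\cond$ for the Artin conductor. Twisting by $\mu$ switches the sign of a parameter and preserves conductors. Conjugate-orthogonal representations have root number $1$ by \cite[Proposition 5.2]{ggp}. So the formula for root numbers of unramified twists gives
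\[
\eps_{\phi'}\equiv\bigl(a\mapsto(-1)^{\cond(a\otimes\phi'^\vee)}\bigr).
\]
We use the right side in place of $\eps_{\phi'}$. After twisting by $\mu$, we may then take all members of a ladder to be conjugate-orthogonal.

Let $k\geq3$ be odd. For $1\leq j\leq k$ choose characters $\alpha_j,\alpha_j'$ of $E^\times/F^\times$ such that $\alpha_j$, $\alpha_j'$ and $\alpha_j/\alpha_j'$ all have conductor $j$. This is possible because the graded pieces of $E^\times/F^\times$ have order $q+1$ or $q$. Let $\Theta$ be the set of these $2k$ characters and let $\phi$ be their direct sum. For $\alpha\in\Theta$ let $\delta_\alpha\colon\Theta\to\mathbb F_2$ be the indicator function of $\alpha$. Define
\[
x\coloneqq\cond+\,\delta_{\alpha_k}\colon\Theta\to\mathbb F_2,\qquad\chi(\alpha)\coloneqq(-1)^{x(\alpha)}.
\]
Let $\pi$ be the representation with enhanced parameter $(\phi\otimes\mu,\chi)$. It lives on the non-quasi-split unitary group in $2k$ variables. It is supercuspidal, because $\phi$ is multiplicity free and trivial on $SL_2(\C)$ (see \cite{moeglinU}).

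\begin{lemma}\label{lem:conductor}
Let $\beta$ be an irreducible representation of $W_E\times SL_2(\C)$ of dimension $d$. Let $\alpha_\beta\in\Theta$ minimize $\cond(\alpha\otimes\beta^\vee)$, and write the minimum as $ds$ with $s\in\Q$. Then
\[
\cond(\alpha\otimes\beta^\vee)=d\max(s,\cond(\alpha/\alpha_\beta))\qquad\text{for all }\alpha\in\Theta.
\]
\end{lemma}
\begin{proof}
We may assume that $\nu=\alpha/\alpha_\beta$ is nontrivial, and hence ramified. Write $\alpha_\beta\otimes\beta^\vee$ as the tensor product of an irreducible representation $\rho$ of $W_E$ and one of $SL_2(\C)$. If $\rho$ is an unramified character, then $ds=d-1$ and the left side is $d\cond(\nu)$, as required.

Otherwise, by minimality, $\rho\otimes\nu$ is not an unramified character either. The conductors for $\alpha_\beta$ and $\alpha$ are then $d(1+t)$, where $t$ is the depth of $\rho$ and of $\rho\otimes\nu$ respectively. The depth of $\rho\otimes\nu$ is at most the larger of the depths of $\rho$ and $\nu$, with equality if these differ. If they agree, equality follows from minimality.
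\end{proof}

\begin{theorem}\label{thm:example}
The geometric wavefront set of $\pi$ is $\{(2k-2,1,1),(k,k)\}$. These orbits have dimensions $2(|\Phi^+|-3)$ and $2(|\Phi^+|-k)$.
\end{theorem}
\begin{proof}
For $\beta$ as in Lemma \ref{lem:conductor}, let $v_\beta\colon\Theta\to\mathbb F_2$ be the function $\alpha\mapsto\cond(\alpha\otimes\beta^\vee)$. Put $c_\beta\coloneqq\sum_\alpha v_\beta(\alpha)$ and $j_\beta\coloneqq\cond(\alpha_\beta)$. For $\alpha\neq\alpha_\beta$ we have $\cond(\alpha/\alpha_\beta)=\max(j_\beta,\cond\alpha)$. So the lemma gives
\begin{equation}\label{eq:v}
v_\beta=y_\beta+c_\beta\delta_{\alpha_\beta},\qquad y_\beta(\alpha)\coloneqq d\max(s,j_\beta,\cond\alpha)\bmod2,
\end{equation}
and $c_\beta=0$ if $s\geq j_\beta$. The first ladder condition says that the sum of the $v_\beta$ over the summands $\beta$ of $\phi_1$ differs from $x$ by a constant.

We first construct ladders of the two shapes. For $\alpha\in\Theta$ of conductor $j$, let $\beta(\alpha)$ be the product of $\alpha$ with a character of $E^\times/F^\times$ of conductor $j-1$. Then $v_{\beta(\alpha)}=\max(j,\cond)+\delta_\alpha$ and $c_{\beta(\alpha)}=1$.

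For the shape $(2k-2,1,1)$ take $\phi_1=1\oplus\beta(\alpha_k)$, $\phi_2=1$ and $\phi_3=0$. We have $v_1+v_{\beta(\alpha_k)}=x+k$. Both $\eps_\phi$ and $\eps_{\phi_2}$ take the values $+1$ and $-1$ on the summands $1$ and $\beta(\alpha_k)$ of $\phi_1$. On $A_{\phi_2}$ any two characters are congruent. So this is a ladder.

For the shape $(k,k)$ take $\phi_2=0$ and
\[
\phi_1=\beta(\alpha_k)\oplus\bigoplus_{j\text{ even}}\bigl(\beta(\alpha_j)\oplus\beta(\alpha_j')\bigr).
\]
The sum of the $v_\beta$ is $k+\delta_{\alpha_k}+\sum_{j\text{ even}}(\delta_{\alpha_j}+\delta_{\alpha_j'})$, which differs from $x$ by a constant. All $c_\beta$ equal $1$, so $\eps_\phi\equiv1$ on $A_{\phi_1}$. So this is a ladder too.

Now consider any ladder with at most two rows. We show that $\dim\phi_1\geq k$. Summands of $\phi_1$ that come in equal or conjugate-dual pairs contribute evenly to all conductors and to the dimension. Discard them, and let $\mathcal B$ be the set of remaining summands, which lie in $A_{\phi_1}$. The second ladder condition gives $c\in\mathbb F_2$ with $c_\beta=c\dim\beta$ for all $\beta\in\mathcal B$. Summing the first condition over $\Theta$ gives $\sum_{\beta\in\mathcal B}c_\beta=1$. Hence $c=1$ and $\dim\phi_1$ is odd.

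For $v\colon\Theta\to\mathbb F_2$ let $J(v)$ be the number of $j<k$ with $v(\alpha_j')\neq v(\alpha_{j+1}')$. This is subadditive and ignores constants, and $J(x)=k-1$. We split $\mathcal B$ into groups and use \eqref{eq:v} on each.
\begin{itemize}
\item If $\dim\beta$ is even, then $v_\beta=y_\beta$ and $J(v_\beta)\leq1$.
\item Fix $j<k$. The odd-dimensional $\beta$ with $j_\beta=j$ all have $y_\beta=\max(j,\cond)$. Their number is even, because $x(\alpha_j)=x(\alpha_j')$. So the sum of their $v_\beta$ is supported on $\{\alpha_j,\alpha_j'\}$ and has $J\leq2$.
\item The odd-dimensional $\beta$ with $j_\beta=k$ have constant $y_\beta$. So the sum of their $v_\beta$ has $J\leq1$.
\end{itemize}
For each non-empty group the bound is at most the total dimension of its members. Hence $k-1\leq\dim\phi_1$. As both $k$ and $\dim\phi_1$ are odd, we get $\dim\phi_1\geq k$.

So $(k,k)$ is the only shape of a ladder with at most two rows. Every partition with at least three rows is dominated by $(2k-2,1,1)$, and this partition is incomparable with $(k,k)$. The result now follows from Theorem \ref{thm:main} and the dimension formula in its proof.
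\end{proof}

\end{document}
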